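\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CT}{\mathcal{T}}

\title[Closed characteristics on almost every level]{Multiplicity of closed characteristics on almost every energy level in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a smooth function on $\R^{2n}$, where $n\ge2$. We prove that for almost every $r$, each compact component of $K^{-1}(r)$ carries infinitely many closed characteristics, or a non-hyperbolic one, or two whose actions have a rational ratio. It follows that for $C^\infty$-generic $K$ there are infinitely many closed characteristics on almost every compact energy level, and that a $C^\infty$-generic closed hypersurface in $\R^{2n}$ has infinitely many closed characteristics. No convexity, contact type or index condition is imposed. This extends a theorem of Prasad from $\R^4$ to all dimensions, and generic theorems of Ekeland and Viterbo to arbitrary hypersurfaces.
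\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $\Sigma$ be a closed connected smooth hypersurface in $\R^{2n}=\C^n$, $n\ge2$, and let $K$ be a smooth function which has $\Sigma$ as a regular component of a level set. This paper is about the number of periodic solutions of
\begin{equation}\label{E:ham}
\dot z=X_K(z)=\sqrt{-1}\,\nabla K(z)
\end{equation}
on $\Sigma$, when nothing is assumed about the shape of $\Sigma$.

A \emph{closed characteristic} on $\Sigma$ is a periodic orbit $z$ of \eqref{E:ham} on $\Sigma$, traversed once and taken up to time shift. We write $z^j$ for its $j$-th iterate. Its \emph{action} is
\[
A(z)=\int_z\lambda,\qquad \lambda=\tfrac12\sum_k(x_k\,dy_k-y_k\,dx_k).
\]
We call $z$ \emph{non-degenerate} if $1$ is not an eigenvalue of its linearized Poincar\'e map, and \emph{hyperbolic} if no eigenvalue has modulus one. The mean index $\mu(z)$ is that of the linearized flow along $z$, viewed as a path in $\mathrm{Sp}(2n)$, cf.\ \cite{Lon02}. If $A(z)\neq0$, we call $\mu(z)/A(z)$ the \emph{mean average index}, as is done for closed geodesics.

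The existence of a closed characteristic was proved by Weinstein \cite{Wei78} for convex hypersurfaces, by Rabinowitz \cite{Rab78} for star-shaped ones, and by Viterbo \cite{Vit87} for those of contact type. For $n\ge3$, Ginzburg \cite{Gin97} and Herman \cite{Her99} found smooth hypersurfaces with no closed characteristic. Such levels are exceptional: by the almost existence theorem of Hofer--Zehnder and Struwe \cite{HZ94,Str90}, almost every compact level of any $K$ carries one.

An irrational ellipsoid has exactly $n$ closed characteristics, so infinitely many can be expected only generically. In the $C^2$ topology this follows from the closing lemma of Pugh and Robinson \cite{PR83}. In the $C^\infty$ topology Herman \cite{Her91} showed that, on certain symplectic tori, periodic orbits can be robustly absent from a whole interval of levels. In $\R^{2n}$, generic existence of infinitely many closed characteristics was proved by Ekeland \cite{Eke84} for convex hypersurfaces with $n\ge3$, and by Viterbo \cite{Vit89} for star-shaped hypersurfaces with $n$ even. For contact forms in dimension three, Irie \cite{Iri15} obtained generic density. More recent multiplicity results, such as \cite{CGGM,CGG24,CGG26}, also concern Reeb flows. Without a contact type condition, Prasad \cite{Pra24} proved in 2024 that a $C^\infty$-generic Hamiltonian on $\R^4$ has infinitely many periodic orbits on almost every compact regular level. His proof uses the theory of holomorphic curves in dimension four. To our knowledge the corresponding problem in $\R^{2n}$, $n\ge3$, has remained open.

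For closed geodesics, Rademacher \cite{Rad94} and Liu and Wang \cite{LW22} obtained generic results from the Fadell--Rabinowitz index \cite{FR78}, which Ekeland and Hofer \cite{EH87} had applied to convex hypersurfaces. The Euler class of the circle action links an infinite sequence of critical levels. If there are finitely many closed geodesics, this forces two of them to have the same mean average index, and a perturbation destroys the coincidence. We carry this scheme over to arbitrary energy levels. The basic result needs no genericity.

\begin{theorem}\label{T:1}
Let $n\ge2$ and $K\in C^\infty(\R^{2n})$. For almost every $r\in\R$, each compact connected component $\Sigma$ of $K^{-1}(r)$ has at least one of the following properties:
\begin{enumerate}
\item $\Sigma$ carries infinitely many closed characteristics;
\item $\Sigma$ carries a non-hyperbolic closed characteristic;
\item $\Sigma$ carries two closed characteristics whose actions are non-zero and have a rational ratio.
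\end{enumerate}
\end{theorem}

From it we derive the following generic results.

\begin{theorem}\label{T:2}
Let $n\ge2$. There is a residual set of $K\in C^\infty(\R^{2n})$, for the compact-open as well as for the Whitney $C^\infty$ topology, such that for almost every $r\in\R$ each compact connected component of $K^{-1}(r)$ carries infinitely many non-degenerate closed characteristics.
\end{theorem}

\begin{theorem}\label{T:3}
Let $n\ge2$. In the space of closed connected smooth hypersurfaces of $\R^{2n}$ with the $C^\infty$ topology, those carrying infinitely many closed characteristics contain a residual set.
\end{theorem}

\begin{remark}
The examples of Ginzburg and Herman show that Theorem \ref{T:1} fails for individual levels. Irrational ellipsoids show that (2) cannot be omitted there, and that Theorem \ref{T:2} does not hold for all $K$.
\end{remark}

\begin{remark}
In \cite{LW22} a curvature condition prevents a single closed geodesic from carrying the whole sequence of critical levels. We have no such condition, and orbits of mean index $1$ or $2$ can indeed link their own iterates. To exclude them we use the Euler class modulo a large prime $p$, for which the Fadell--Rabinowitz index of an orbit $z^j$ is $1$ if $p\nmid j$ and infinite if $p\mid j$.

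The idea of combining Smith theory with a bound on the lifetime of homology classes is due to Shelukhin \cite{She22}. For Reeb flows it is due to \c{C}ineli, Ginzburg and G\"urel \cite{CGG24,CGG26}, who also group orbits by the ratio of action to mean index. Such a bound was applied to hyperbolic orbits in \cite{CGGM}. The main new step here is Lemma \ref{L:upper}, a Smith inequality which keeps track of the lowest degrees. It comes from filtering the localized complex by the mean average index.
\end{remark}

Section \ref{S:morse} sets up Morse theory for a finite dimensional reduction of the action functional. In Section \ref{S:FR} we construct Hamiltonians adapted to a set of levels of positive measure and localize their cohomology at the Euler class. Theorem \ref{T:1} is proved in Section \ref{S:mult}, and Theorems \ref{T:2} and \ref{T:3} in Section \ref{S:generic}.

\section{Morse theory for closed characteristics}\label{S:morse}

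Let $S^1=\R/\Z$, and let $G:S^1\times\R^{2n}\to\R$ be smooth and equal to a constant $m$ outside a compact set. On $E=H^{1/2}(S^1,\C^n)$ consider
\[
f_G(x)=\pi\sum_{k\in\Z}k|x_k|^2-\int_0^1G(t,x(t))\,dt,\qquad x=\sum_k e^{2\pi\sqrt{-1}kt}x_k .
\]
Its critical points are the $1$-periodic orbits of $G$. Write $E=E^-\oplus E^0\oplus E^+$ according to the sign of $k$, let $E_N$ consist of the modes $|k|\le N$, and put $E_N^\pm=E_N\cap E^\pm$. If $2\pi(N+1)>\sup|\nabla^2G|$, then $f_G$ is strongly convex in the modes $k>N$ and strongly concave in the modes $k<-N$. The saddle point reduction of Amann and Zehnder \cite{AZ80} is the smooth function
\[
F_G(v)=\min_{w^+}\max_{w^-}f_G(v+w^++w^-),\qquad v\in E_N,
\]
where $w^+$ and $w^-$ range over these two spaces of modes. We always take $N$ large enough for the finitely many Hamiltonians under discussion, and put $d_N=n(2N+1)$. The following facts will be used.

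\begin{enumerate}
\item[(R1)] The critical points of $F_G$ correspond to those of $f_G$, with the same values. If $\gamma$ is the linearized flow along an orbit, the nullity is $\dim\ker(\gamma(1)-I)$ and the Morse index is $d_N+i(\gamma)$, where $i(\gamma)$ is the Maslov-type index \cite[Chapter 6]{Lon02}. We call $i(\gamma)$ the \emph{index} of the critical point.
\item[(R2)] $|F_G-F_{G'}|\le\sup|G-G'|$.
\item[(R3)] If $G$ is autonomous, $F_G$ is $S^1$-invariant. The map $v\mapsto v(l\,\cdot)$ identifies $E_{[N/l]}$ with the subspace of $E_N$ fixed by $\Z_l$, and there $F_G$ equals $l\,F_{G/l}$.
\item[(R4)] $F_G$ satisfies the Palais--Smale condition at all levels other than $-m$.
\end{enumerate}
Here (R2) is clear and (R3) follows from the uniqueness of the saddle point. For (R4), a Palais--Smale sequence of $F_G$ gives one of $f_G$. Since $\nabla G$ is bounded, its components $x^\pm$ are bounded. If $|x^0|\to\infty$, then $\nabla G(x)\to0$ in $L^2$, so $x^\pm\to0$ and $f_G\to-m$.

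Let $p$ be an odd prime. All cohomology has coefficients in $\F=\F_p$. With $X_c=\{F_G\le c\}$ we write
\[
H^k(a,b)=H^{k+d_N}(X_b,X_a),\qquad H^k_{S^1}(a,b)=H^{k+d_N}_{S^1}(X_b,X_a),
\]
the latter for autonomous $G$. It is a module over $H^*(BS^1)=\F[u]$, where $u$ is the Euler class, and there is the Gysin sequence
\begin{equation}\label{E:gysin}
\cdots\to H^{k-2}_{S^1}(a,b)\xrightarrow{\ u\ }H^k_{S^1}(a,b)\to H^k(a,b)\to\cdots .
\end{equation}

Fix a ball $B\subset\R^{2n}$. The next lemma is the usual displacement argument, cf.\ \cite{HZ94,Ush11}.

\begin{lemma}\label{L:depth}
There is $C>0$, depending only on $B$, with the following property. If $G$ is autonomous and $G-m$ is supported in $B$, then for $-m+C<a<b$ the inclusion $(X_b,X_a)\subset(X_{b+C},X_{a+C})$ is zero in homology and cohomology.
\end{lemma}

\begin{proof}
Choose a compactly supported Hamiltonian $L_t$, vanishing for $t$ near $0$ and $1$, with $\varphi_L^1(B)\cap B=\emptyset$. For any Hamiltonian $L$ let $S_L(y)=\int_0^1(\lambda(\dot x)-L_t(x))\,dt$, where $x(t)=\varphi^t_L(y)$. Put $e=\sup|L|$ and $C=2e+\sup|S_L|$.

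The Hamiltonian $G'_t=G+L_t\circ(\varphi_G^t)^{-1}$ generates $\varphi_G^t\varphi_L^t$, and $S_{G'}=S_L+S_G\circ\varphi^1_L$. The fixed points of $\varphi_G^1\varphi_L^1$ are those of $\varphi_L^1$, and they lie outside $B$. So all critical values of $F_{G'}$ are at most $-m+\sup|S_L|<a$. By (R2) our inclusion factors through the pair $(\{F_{G'}\le b+e\},\{F_{G'}\le a+e\})$, which is acyclic by (R4).
\end{proof}

The dimension $n$ enters the proof of Theorem \ref{T:1} only through the following linking argument, cf.\ \cite[Chapter 3]{HZ94}.

\begin{lemma}\label{L:link}
Suppose in addition that $G\ge0$, that $G$ vanishes near the origin, and that $m>2C+1$. Then $H^{n+1}(\delta_0,b)\ne0$ for all sufficiently small $\delta_0>0$ and all $b\ge C+1$.
\end{lemma}

\begin{proof}
On $E^-\oplus E^0$ we have $f_G\le0$, and $f_G\le-C-1$ outside a bounded set. Indeed, either the quadratic term is at most $-C-1$, or $x^-$ is bounded and then $\int G(x)\to m$ as $|x^0|\to\infty$. Hence a large ball $D\subset E_N^-\oplus E^0$ satisfies $D\subset X_0$ and $\partial D\subset X_{-C-1}$. Its dimension is $d_N+n$.

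Near the origin of $E_N$ the saddle point is $w^\pm=0$, so $F_G(v)=\pi\sum k|v_k|^2$ there. On a small closed ball $D^+\subset E_N^+$ we thus have $F_G\ge0$, and $F_G>\delta_0$ on $\partial D^+$ if $\delta_0$ is small. Since $D$ meets $D^+$ transversally in one point, $[D]\neq0$ in $H_{d_N+n}(X_{\delta_0},X_{-1})$. By Lemma \ref{L:depth}, $[D]=0$ in $H_{d_N+n}(X_b,X_{-1})$. The sequence of the triple $(X_b,X_{\delta_0},X_{-1})$ gives the claim.
\end{proof}

Finally we recall the Hirsch--Brown model, cf.\ \cite{AP93}. Let $G$ be autonomous, let $-m<a<b$ be regular values, and suppose that the critical points between them form finitely many non-degenerate circles. Let $\CC$ be the direct sum of the local groups $H^*(c-0,c+0)$ over the critical values $c\in(a,b)$. We call $c$ the \emph{level} of that summand, and write $\CC(a',b')$ for the part with levels in $(a',b')$.

\begin{lemma}\label{L:model}
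There is an $\F[u]$-linear differential
\[
D=d+uD_1+u^2D_2+\cdots
\]
of degree one on $\F[u]\otimes\CC$ such that $D$ does not lower the level and $d$ raises it strictly. For regular values $a\le a'<b'\le b$, the subquotients $(\CC(a',b'),d)$ and $(\F[u]\otimes\CC(a',b'),D)$ compute $H^*(a',b')$ and $H^*_{S^1}(a',b')$, compatibly with the sequences of triples.
\end{lemma}

\begin{proof}
Multiplication by a cocycle representing $u$ makes the Borel cochains of $(X_b,X_a)$ a differential graded $\F[u]$-module, filtered by the level. By \eqref{E:gysin}, the cone of $u$ on any subquotient computes the ordinary cohomology of the corresponding pair. Hence the quotient belonging to one critical value $c$ has a minimal semifree resolution $\F[u]\otimes H^*(c-0,c+0)$, whose differential vanishes modulo $u$. Starting from the highest level, lift the connecting maps to these resolutions and form the successive cones. This gives a filtered quasi-isomorphism from $\F[u]\otimes\CC$ to the Borel cochains. Reducing modulo $u$ gives the statement about $d$.
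\end{proof}

\section{The Fadell--Rabinowitz class for hyperbolic closed characteristics}\label{S:FR}

In this section and the next we assume that Theorem \ref{T:1} fails for some $K$.

Almost every value of $K$ is regular. The compact regular components of level sets are covered by countably many open sets, on each of which $K$ is a proper submersion with connected fibers onto an interval. Likewise, the hyperbolic closed characteristics are covered by countably many smooth families parametrized by the energy. So there is one such open set, with fibers $\Sigma_r$, and there are families $z_1(r),\dots,z_\ell(r)$ of hyperbolic closed characteristics, such that the following set has positive outer measure:
\[
S=\{r\mid \text{(3) fails on $\Sigma_r$, and the $z_i(r)$ are distinct and are all its closed characteristics}\}.
\]
Replacing $K$ by $-K$ if necessary, we assume that the compact domain bounded by $\Sigma_r$ grows with $r$. Let $T_i(r)$ and $A_i(r)$ be the period and the action of $z_i(r)$. Then $A_i'=T_i>0$, so each $A_i$ has at most one zero. After adding a constant to $K$ we may therefore assume:
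\begin{itemize}
\item $0\in S$, and $S\cap(0,\varepsilon)$ has positive outer measure for every $\varepsilon>0$;
\item for $|r|\le r_0$ we have $T_-\le T_i(r)\le T_+$ and $|A_i(r)|\ge a_0$, with positive constants $r_0,T_\pm,a_0$.
\end{itemize}
We also assume that the origin lies inside $\Sigma_0$, and we take $B$ to contain $\Sigma_{r_0}$.

Write $A_i=A_i(0)$, and number the families so that $A_i>0$ exactly for $i\le s$. The ratios of distinct $A_i$ are irrational. The mean index $\mu_i=\mu(z_i(r))$ is an integer independent of $r$, by hyperbolicity.

\begin{lemma}\label{L:test}
Let $m,\Lambda>0$, let $p$ be an odd prime, and let $\eta>0$ be small. There is an autonomous $G$ with $0\le G\le m$, vanishing inside $\Sigma_0$ and equal to $m$ outside $\Sigma_{r_0}$, such that the following holds for $q=1$ and $q=p$. The critical points of $F_{qG}$ with values in $(0,\Lambda]$ form non-degenerate circles, each of which lies over some $z_i(r)^j$ with $i\le s$, has isotropy group $\Z_j$, and is of one of two types:
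\begin{itemize}
\item \emph{inner}, with index $j\mu_i$ and value within $\eta$ of $jA_i$;
\item \emph{outer}, with index $j\mu_i-1$ and value within $\eta$ of $jA_i-qm$.
\end{itemize}
Each pair $(i,j)$ gives at most one circle of each type, and gives an inner one if $jA_i\le\Lambda-\eta$. The negative bundle of a circle is non-orientable exactly when $\mu_i$ is odd and $j$ is even.
\end{lemma}

\begin{proof}
For $P>0$ let $O_P$ be the set of $r\in(-r_0,r_0)$ such that every periodic orbit on $\Sigma_r$ of period at most $P$ is an iterate of some $z_i(r)$. It contains $S\cap(-r_0,r_0)$. It is open, because orbits of bounded period form a compact set and all $z_i(r)^j$ are non-degenerate.

Put $J=(\Lambda+pm)/a_0$ and $\sigma=(J+1)T_+$. Choose $\varepsilon>0$ so small that $[0,\varepsilon]\subset O_{p\sigma}$, $\sigma\varepsilon<m$, and $J|A_i(r)-A_i|<\eta/2$ on $[0,\varepsilon]$. Choose an open interval $I$ with closure in $(0,\varepsilon)$ such that $S\cap I$ has outer measure $\theta>0$, and put $\sigma'=\sigma+2m/\theta$. The open set $O_{p\sigma'}\cap I$ has measure at least $\theta$. It therefore supports smooth functions $g$ with $0\le g\le2m/\theta$ and with any prescribed integral in $(0,m]$.

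Let $\psi$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\psi'>0$ in between. For small $\tau>0$ define $h$ by $h(0)=0$ and
\[
h'(r)=\sigma\,\psi(r/\tau)\,\psi((\varepsilon-r)/\tau)+g(r),
\]
where $g$ is chosen so that $h(\varepsilon)=m$. Let $G=h(r)$ on $\Sigma_r$, extended by the constants $0$ and $m$.

The constant orbits of $qG$ have values $0$ and $-qm$. A non-constant $1$-periodic orbit on $\Sigma_r$ is an orbit of $K$ of period $qh'(r)$. This period is at most $p\sigma$ off the support of $g$ and at most $p\sigma'$ on it. So the orbit is some $z_i(r)^j$, where
\begin{equation}\label{E:slope}
qh'(r)=jT_i(r),
\end{equation}
and its value is $jA_i(r)-qh(r)$. If this value lies in $(0,\Lambda]$, then $i\le s$ and $j\le J$. For such $j$, \eqref{E:slope} confines $h'(r)$ to the compact subset $[T_-/p,JT_+]$ of $(0,\sigma)$. Hence $r\in(0,\tau)\cup(\varepsilon-\tau,\varepsilon)$ and $|h''(r)|\ge\mathrm{const}/\tau$. For small $\tau$, \eqref{E:slope} thus has exactly one solution in $(0,\tau)$, where $(h'/T_i)'>0$, and exactly one in $(\varepsilon-\tau,\varepsilon)$, where $(h'/T_i)'<0$. These give the inner and the outer circle. Their values are as stated once $p\sigma\tau<\eta/2$.

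The linearized flow preserves the tangent planes of the cylinder $\bigcup_rz_i(r)$ and their symplectic complements. On the former it is a shear with the sign of $(h'/T_i)'$, and on the latter it is hyperbolic. So the nullity is one. The hyperbolic part and the rotation of an adapted frame contribute $j\mu_i$ to the index. A positive shear contributes $0$ and a negative shear contributes $-1$, cf.\ \cite{Lon02}.

The negative bundle is orientable if and only if the $(-1)$-eigenspace of the generator of $\Z_j$ on a fiber has even dimension. This eigenspace is zero for odd $j$. For even $j$, its dimension is the difference of the Morse indices on the subspaces fixed by $\Z_{j/2}$ and by $\Z_j$. By (R1), (R3) and the computation just made, this is congruent to $2\mu_i-\mu_i$ modulo $2$.
\end{proof}

By the Thom isomorphism, a circle of index $k$ with non-orientable negative bundle has no local cohomology. Any other circle is called \emph{good}. It contributes two \emph{generators} to $\CC$, of degrees $k$ and $k+1$, and its local equivariant cohomology is $H^{*-k}(B\Z_j)$. This is concentrated in degree $k$ if $p\nmid j$, and is one-dimensional in every degree $\ge k$ if $p\mid j$.

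If $s=0$, Lemmas \ref{L:link} and \ref{L:test} contradict each other. So $s\ge1$, and we put $\bar A=\max_{i\le s}A_i$. Below, end points of intervals of levels are understood to be moved slightly if they are not regular.

\begin{lemma}\label{L:zero}
We have $\mu_i\ne0$ for all $i\le s$.
\end{lemma}

\begin{proof}
Suppose $\mu_1=0$. Choose $m>C$ such that $A_1+m$ is not an integer multiple of any $A_i$. Among the numbers $jA_i$ and $jA_i-m$, the value $A_1$ then occurs only once and is isolated. Take $p$ large, put $c=pA_1$, and apply Lemma \ref{L:test} with $\Lambda=2c$. Consider the critical circles of $F_{pG}$ with values within $2C+2$ of $c$. For large $p$:
\begin{itemize}
\item the only one with $p\mid j$ is the inner circle over $z_1^p$, which is good and has index $0$;
\item the others have index $0$ or $-1$, or an index of absolute value at least $6$.
\end{itemize}
It follows that $H^{-2}_{S^1}=0$ for all subintervals. Moreover $H^2_{S^1}=\F$ for all subintervals containing the value of that inner circle, and the restriction maps between these groups are isomorphisms.

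On the other hand, by Lemma \ref{L:depth} and \eqref{E:gysin}, the image of $H^k_{S^1}(a+C,b+C)$ in $H^k_{S^1}(a,b)$ is divisible by $u$. Applying this twice, the image of
\[
H^2_{S^1}(c-1,c+2C+1)\to H^2_{S^1}(c-2C-1,c+1)
\]
lies in $u^2H^{-2}_{S^1}=0$. This is a contradiction.
\end{proof}

The mean average indices $\alpha_i=\mu_i/A_i$, $i\le s$, are therefore non-zero and pairwise distinct. We order them so that $\alpha_1>\dots>\alpha_s$, put $\bar\alpha=\max|\alpha_i|$, and fix the following data in turn.
\begin{itemize}
\item $\Delta=C+4\bar A+2$, and $t_0>2\Delta$ such that
\begin{equation}\label{E:t0}
t_0|\alpha_i-\alpha_{i'}|>2+\bar\alpha\Delta\qquad\text{for }i\ne i'.
\end{equation}
\item $0<\delta<\min_{i\le s} A_i$ and $b>t_0+\Delta+(n+3)\bar A$, neither a rational multiple of any $A_i$.
\item An integer $R>2b\bar\alpha+n+3$, and $m>\max\{2C+1,(R+12)\bar A\}$.
\item An odd prime $p$ with $p\delta>t_0$.
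\item $G$ as in Lemma \ref{L:test}, with $\Lambda=3pb$. We take $\eta<1/2$ so small that the values of the inner circles are ordered, among themselves and relative to $\delta,b,p\delta,pb$, in the same way as the distinct numbers $jA_i$.
\end{itemize}
Since $j\mu_i=\alpha_i\cdot jA_i$, \eqref{E:t0} gives
\begin{equation}\label{E:sep}
jA_i\ge t_0,\quad |j'A_{i'}-jA_i|\le\Delta,\quad |j'\mu_{i'}-j\mu_i|\le2\quad\Longrightarrow\quad i'=i .
\end{equation}
For $q\in\{1,p\}$ we reduce $f_{qG}$ to $E_{qN}$ and apply Lemma \ref{L:model} on $(\delta,2qb)$. By the choice of $R$ and $m$, at levels in $(0,2qb)$,
\begin{equation}\label{E:gap}
|\deg|\le qR-2\ \text{ for inner generators},\qquad |\deg|\ge qR+10\ \text{ for outer ones}.
\end{equation}
Let $\CC_q$ be the span of the inner generators. By \eqref{E:gap} it is a direct summand for $d$.

\begin{lemma}\label{L:self}
We have $\mu_i\in\{1,2\}$ for all $i\le s$. Let $q\in\{1,p\}$ and let $y\in\CC_q$ be the generator of degree $j\mu_i+1$ of a good inner circle with $t_0\le jA_i\le qb$. Then $dy$ has a non-zero coefficient at the generator of degree $j\mu_i+2$ of the inner circle $(i,j+2/\mu_i)$.
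\end{lemma}

\begin{proof}
Let $c$ be the level of $y$. If $y$ spanned a direct summand of $\CC_q(c-C-1,c+C+1)$, the map $H^*(c-1,c+C+1)\to H^*(c-C-1,c+1)$ would be non-zero, contrary to Lemma \ref{L:depth}. So in this interval there is a generator $x$ for which either $y$ occurs in $dx$, or $x$ occurs in $dy$. By \eqref{E:sep}, $x$ belongs to a good inner circle $(i,j')$.

In the first case $j'<j$ and $\deg x=j\mu_i$, which forces $(j-j')\mu_i=1$. Then $\mu_i=1$ and one of $j,j'$ is even, so the two circles are not both good. In the second case $j'>j$ and $\deg x=j\mu_i+2$, so $(j'-j)\mu_i$ is $1$ or $2$. The value $1$ is excluded as before. Hence $(j'-j)\mu_i=2$, and both claims follow, since each $i$ has an odd $j$ with $t_0\le jA_i\le b$.
\end{proof}

In particular all $\alpha_i$ are positive, and the outer generators have degree at least $qR+10$. We label the generators of $\CC_q$ by the index $k=j\mu_i$. They are
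\[
x_{i,k}\ \text{ of degree }k,\qquad y_{i,k}\ \text{ of degree }k+1,\qquad k\in\{\mu_i,\mu_i+2,\mu_i+4,\dots\},
\]
and their level is within $\eta$ of $k/\alpha_i$. Lemma \ref{L:self} says that $x_{i,k+2}$ occurs in $dy_{i,k}$ when $t_0\le k/\alpha_i\le qb$.

By \eqref{E:gap}, $\F[u]\otimes\CC_q$ is a subcomplex for $D$ which agrees with the whole model in degrees at most $qR+9$. Let $\CT$ be the $\Z_2$-graded complex obtained from $\F[u]\otimes\CC_p(p\delta,pb)$ by setting $u=1$. We still write $D$ for its differential.

\begin{lemma}\label{L:loc}
If $\delta\le a'<b'\le b$ and $pa',pb'$ are regular values of $F_{pG}$, there is an isomorphism of $\Z_2$-graded spaces
\[
H(\CT(pa',pb'))\cong H(\CC_1(a',b')),
\]
compatible with the sequences of triples.
\end{lemma}

\begin{proof}
Let $Y$ be the pair of sublevel sets of $F_{pG}$ at $pb'$ and $pa'$. By (R3), its $\Z_p$-fixed pair $X$ is the pair of sublevel sets of $F_G$ at $b'$ and $a'$. The degree shifts $d_{pN}$ and $d_N$ differ by an even number, and we suppress them. For $pR+2\le e\le pR+5$, the group $H^e_{S^1}(Y)$ is the part of $H(\CT(pa',pb'))$ of the parity of $e$.

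Since $\Z_p$ acts trivially on $X$, we have $H^*_{\Z_p}(X)=H^*(X)\otimes\F[u]\otimes\Lambda(\vartheta)$ with $\deg\vartheta=1$. The Leray--Hirsch theorem for the circle bundle between the two Borel constructions gives $H^*_{\Z_p}(X)=H^*_{S^1}(X)\oplus\vartheta H^*_{S^1}(X)$. Dividing by $\vartheta$, we obtain a natural isomorphism $H^*_{S^1}(X)\cong H^*(X)\otimes\F[u]$. Restrict to $X$, set $u=1$, and project to the degrees at most $R$. This defines
\[
\Phi:H^e_{S^1}(Y)\longrightarrow\bigoplus_{k\le R,\ k\equiv e\ (2)}H^k(X).
\]
By \eqref{E:gap}, the target is the corresponding part of $H(\CC_1(a',b'))$, and $H^R(X)=H^{R+1}(X)=0$ for every interval. So $\Phi$ is a morphism of the $\Z_2$-graded exact sequences of triples. By the five lemma and excision, it suffices to check that $\Phi$ is an isomorphism for the local pair of one critical circle.

For an outer circle both sides vanish, by \eqref{E:gap}. For an inner circle both sides are the $u$-localizations of the equivariant cohomology of the local pair and of its fixed pair. There $\Phi$ is an isomorphism by Borel's localization theorem, which states that restriction to the $\Z_p$-fixed set of a finite $S^1$-CW pair becomes an isomorphism on $H^*_{S^1}(\,\cdot\,;\F_p)$ once $u$ is inverted \cite[\S3.1]{AP93}.
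\end{proof}

\section{Multiplicity results of closed characteristics}\label{S:mult}

In this section we estimate the cohomology $V=H(\CC_1(\delta,b))$ in degrees at least $3$ in two incompatible ways.

\begin{lemma}\label{L:lower}
We have $\dim V^{\ge3}\ge s+1$.
\end{lemma}

\begin{proof}
All critical circles of $F_G$ with values in $(0,\delta)$ are outer. So Lemma \ref{L:link} and \eqref{E:gap} give $V^{n+1}\neq0$, and $n+1\ge3$.

For each $i$ take the largest $k$ such that $y=y_{i,k}$ has level less than $b$, and put $b'=b+2\bar A$. By \eqref{E:sep}, the only generator of degree $k+1$ or $k+2$ whose level lies above that of $y$ and below $b'$ is $x_{i,k+2}$. Its level exceeds $b$. Hence $y$ is a cocycle in $\CC_1(\delta,b)$.

If $y=dx$ in $\CC_1(\delta,b)$, then the same equation holds in $\CC_1(\delta,b')$, as no generator of degree $k+1$ has been added. This gives $dy=0$ in $\CC_1(\delta,b')$, contrary to Lemma \ref{L:self}. So $y$ defines a non-zero class, of degree $k+1>b/\bar A-1>n+1$. By \eqref{E:sep} these $s$ degrees are distinct.
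\end{proof}

We call the span of the generators with first subscript $i$ the $i$-th \emph{tower}.

\begin{lemma}\label{L:tri}
There is a $\Z_2$-graded complex $(\CT',D')$, with basis the generators $x_{i,pk}$ and $y_{i,pk}$ of $\CT$, which has the following properties.
\begin{enumerate}
\item $D'$ raises the level strictly, and Lemma \ref{L:loc} holds with $\CT'$ in place of $\CT$.
\item The sum $\CT'_{\ge i}$ of the towers $i,i+1,\dots,s$ is a subcomplex.
\item The cohomology of $\CT'_{\ge i}/\CT'_{\ge i+1}$ is two-dimensional, and $\beta_i=x_{i,p\mu_i}$ represents a non-zero class in it.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a generator with label $(i',k')$ occurs in the $D$-image of a generator with label $(i,k)$. Since $D$ has degree one and $\deg u=2$, we have $k'\le k+2$. Since $D$ does not lower the level, $k'/\alpha_{i'}\ge k/\alpha_i>p\delta>t_0$. If $\alpha_{i'}>\alpha_i$, these inequalities contradict \eqref{E:t0}. So $i'\ge i$, that is, $D$ preserves the filtration by towers.

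Inside one tower, the same constraints and the fact that $d$ raises the level strictly leave only
\[
x_{i,k}\mapsto0,\qquad y_{i,k}\mapsto c_{i,k}\,x_{i,k}+c'_{i,k}\,x_{i,k+2},
\]
where the last term is absent at the top of the tower. By Lemma \ref{L:self}, $c'_{i,k}\ne0$. The circle with label $(i,k)$ is fixed by $\Z_p$ exactly when $p\mid k$. So Lemma \ref{L:loc}, applied to a small interval around its level, shows that $c_{i,k}\ne0$ exactly when $p\nmid k$.

For each $(i,k)$ with $p\nmid k$ in turn, divide by the acyclic subcomplex spanned by $y_{i,k}$ and its differential. This removes $x_{i,k}$ and $y_{i,k}$ from the basis. The two generators have the same level and lie in the same tower. Hence the quotient map preserves both filtrations, and it is a quasi-isomorphism on each level and on each tower. The resulting complex $\CT'$ satisfies (1) and (2).

Inside the $i$-th tower, the labels $pk+2,\dots,pk+2(p-1)$ are not divisible by $p$. Therefore $D'$ maps $y_{i,pk}$ to a non-zero multiple of $x_{i,p(k+2)}$, a product of the coefficients $c'$ and of inverses of the coefficients $c$, unless $y_{i,pk}$ is the last generator of the tower. The cohomology of the tower is thus spanned by the first $x$, which is $x_{i,p\mu_i}$, and by the last $y$.
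\end{proof}

\begin{lemma}\label{L:upper}
We have $\dim V^{\ge3}\le s$.
\end{lemma}

\begin{proof}
Let $I$ be the set of those $i$ for which the class of $\beta_i$ lifts to $H(\CT'_{\ge i})$. For $\mu=1,2$ let $I_\mu=\{i\in I\mid\mu_i=\mu\}$, and let $s_\mu$ be the number of all $i\le s$ with $\mu_i=\mu$.

Consider the exact sequence of the pair $\CT'_{\ge i+1}\subset\CT'_{\ge i}$. By Lemma \ref{L:tri}(3), the difference $\dim H(\CT'_{\ge i})-\dim H(\CT'_{\ge i+1})$ equals $2$ minus twice the rank of the connecting map. This rank is at least one if $i\notin I$. Hence
\begin{equation}\label{E:total}
\dim V=\dim H(\CT')\le2|I_1|+2|I_2| .
\end{equation}

Let $Z^\mu$ be the space of cocycles of degree $\mu$ in $\CC_1(\delta,b)$. We claim that
\begin{equation}\label{E:cocycles}
\dim Z^\mu\ge|I_\mu|,\qquad\mu=1,2 .
\end{equation}
For $i\in I_\mu$ choose a cocycle $\xi_i\in\CT'_{\ge i}$ of parity $\mu$ whose component in the $i$-th tower is $\beta_i$. These cocycles are linearly independent. Let $\xi$ be a non-zero element of their span, and let $i$ be the smallest index which has a non-zero coefficient. Then $\xi\in\CT'_{\ge i}$, and $\beta_i$ occurs in $\xi$. Since $\xi$ has a fixed parity, it has a unique term of lowest level. Let $(i',pk)$ be the label of that term. We have $i'\ge i$ and $k/\alpha_{i'}\le\mu/\alpha_i$, and so
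\[
k\le\mu\,\alpha_{i'}/\alpha_i\le\mu .
\]
For $\mu=1$ the term is therefore $x_{i',p}$. For $\mu=2$ it is $y_{i',p}$ or $x_{i',2p}$. In each case the corresponding generator $g\in\{x_{i',1},y_{i',1},x_{i',2}\}$ of $\CC_1$ has degree exactly $\mu$.

Let $c$ be the level of $g$. The cocycle $\xi$ lies in $\CT'(pc-0,pb)$ and restricts to a non-zero class on the level $pc$. By Lemma \ref{L:tri}(1), the restriction
\[
H(\CC_1(c-0,b))\to H(\CC_1(c-0,c+0))
\]
is non-zero in parity $\mu$. In this parity its target is spanned by $g$. So $Z^\mu$ contains a cocycle whose term of lowest level is $g$. By Gaussian elimination, exactly $|I_\mu|$ different lowest terms occur in the span of the $\xi_i$. This proves \eqref{E:cocycles}.

The complex $\CC_1(\delta,b)$ vanishes in degrees $\le0$ and has dimension $s_1$ in degree $1$. Thus $\dim V^1=\dim Z^1$ and $\dim V^2=\dim Z^2-(s_1-\dim Z^1)$, and \eqref{E:cocycles} gives
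\[
\dim V^{\le2}\ge2|I_1|+|I_2|-s_1 .
\]
Subtracting this from \eqref{E:total}, we get $\dim V^{\ge3}\le|I_2|+s_1\le s_2+s_1=s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
If the theorem failed, the constructions of Section \ref{S:FR} would apply, and Lemmas \ref{L:lower} and \ref{L:upper} would contradict each other.
\end{proof}

\section{Generic properties of Hamiltonians and hypersurfaces}\label{S:generic}

Suppose that the linearized Poincar\'e map of a closed characteristic has $2c>0$ eigenvalues $e^{\pm2\pi\sqrt{-1}\theta_1},\dots,e^{\pm2\pi\sqrt{-1}\theta_c}$ on the unit circle. The closed characteristic is of \emph{twist type} if $\sum k_j\theta_j\notin\Z$ for all integer vectors with $0<\sum|k_j|\le4$, and if the matrix of first Birkhoff coefficients on a center manifold is invertible. By the Birkhoff--Lewis theorem in the form given by Moser \cite{Mos77}, see also \cite[\S3.3]{Kli78}, every neighborhood of a closed characteristic of twist type contains infinitely many closed characteristics of the same energy.

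Being hyperbolic or of twist type is an open condition on the $3$-jet of the Poincar\'e map, and it implies non-degeneracy. The remaining jets form a null set in the group of symplectic $3$-jets at the origin. Indeed, resonant linear parts lie in a proper algebraic subset. For a non-resonant linear part, changing the cubic terms translates the Birkhoff matrix by an arbitrary symmetric matrix.

Let $B_k$ be the closed ball of radius $k$ about the origin. The next lemma is a measure theoretic form of the perturbation results of Robinson \cite{Rob70} and Takens \cite{Tak70}.

\begin{lemma}\label{L:pert}
Let $K\in C^\infty(\R^{2n})$ and $k\ge1$. There are functions $K'$ arbitrarily $C^\infty$-close to $K$, and equal to $K$ outside $B_{k+2}$, such that for almost every $r$:
\begin{enumerate}
\item every closed characteristic of $K'$ in $B_k$ with energy $r$ is hyperbolic or of twist type;
\item no two of them have non-zero actions with a rational ratio.
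\end{enumerate}
\end{lemma}

\begin{proof}
Choose smooth functions $g_1,g_2,\dots$, supported in $B_{k+2}$, whose restrictions span a dense subspace of $C^\infty(B_{k+1})$. Scale them so that $K_\nu=K+\sum\nu_jg_j$ is smooth and as close to $K$ as required for all $\nu\in Q=[-2,2]^{\mathbb N}$. Give $Q$ the product of the uniform measures on $[-1,1]$. The pairs $(\nu,r)$ violating (1) or (2) form a $\sigma$-compact set. By Fubini's theorem it suffices to fix $r$ and show that almost every $\nu$ satisfies (1) and (2). By the Lindel\"of property we may work near one parameter $\nu^0\in[-1,1]^{\mathbb N}$, and near one or two closed characteristics of $K_{\nu^0}$.

Near a point of such a closed characteristic choose symplectic coordinates $(q_1,p_1,y)$ with $K_{\nu^0}=r+p_1$. For $\nu$ near $\nu^0$, the Poincar\'e map $P_\nu$ of $\{q_1=0,\,K_\nu=r\}$ is a symplectic map in the variable $y\in\R^{2n-2}$. Adding $t\chi(q_1)g(y)$ to $K_{\nu^0}$ near this piece of the orbit, where $\chi$ is a bump function of integral one, composes $P_{\nu^0}$ with the time-$t$ flow of $g$. Polynomials $g$ of degree at most four give all infinitesimal variations of the symplectic $3$-jet, including its constant term. By density, the map $\nu\mapsto j^3_yP_\nu$ is therefore a submersion in finitely many of the coordinates, say $\nu'$. This remains true for nearby $(y,\nu)$.

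Fix the other coordinates. Then $M=\{(y,\nu')\mid P_\nu(y)=y\}$ is a manifold of dimension $\dim\nu'$, and the $3$-jet at the fixed point is a submersion from $M$ to the group of jets at the origin. So the points of $M$ violating (1) form a null set. Their image under the projection to $\nu'$, a smooth map between manifolds of equal dimension, is null as well. This proves (1).

For (2) it now suffices to consider two distinct non-degenerate closed characteristics $z,z'$. They depend smoothly on $\nu$, and $\partial A(z)/\partial\nu_j=-\int_zg_j\,dt$. Since $z$ and $z'$ are disjoint, the pair $(A(z),A(z'))$ is a submersion in finitely many coordinates. So its ratio is rational only on a null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
Let $Z_k(K)$ be the set of $r$ for which $K^{-1}(r)$ has a connected component $\Sigma\subset B_k$ such that $|\nabla K|\ge1/k$ on $\Sigma$ and $\Sigma$ carries fewer than $k$ non-degenerate closed characteristics.

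Let $K_j\to K$ smoothly on $B_{k+1}$, and let $r_j\in Z_k(K_j)$ converge to $r$. By the implicit function theorem, a subsequence of the corresponding components converges smoothly to a component of $K^{-1}(r)$. Non-degenerate closed characteristics persist under perturbation, so $r\in Z_k(K)$. Thus $Z_k(K)$ is compact and depends upper semicontinuously on $K$. Hence
\[
\mathcal U_{k,l}=\{K\mid Z_k(K)\text{ has measure less than }1/l\}
\]
is open in both topologies.

Let $K'$ be given by Lemma \ref{L:pert}. By Theorem \ref{T:1}, for almost every $r$ each compact component of $K'^{-1}(r)$ in $B_k$ carries infinitely many closed characteristics or one of twist type. In the second case it also carries infinitely many, by the Birkhoff--Lewis theorem. All of them are non-degenerate. So $Z_k(K')$ is a null set, and $\mathcal U_{k,l}$ is dense.

For $K\in\bigcap_{k,l}\mathcal U_{k,l}$ the set $\bigcup_kZ_k(K)$ is null. Every regular value outside it has the required property.
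\end{proof}

\begin{proof}[Proof of Theorem \ref{T:3}]
The hypersurfaces with at least $k$ non-degenerate closed characteristics form an open set. Any $\Sigma$ is a regular component of the zero level of some $K$. Approximate $K$ by a function $K'$ from Theorem \ref{T:2}, and choose $r$ close to $0$ outside the exceptional null set of $K'$. Then $K'^{-1}(r)$ has a component which is $C^\infty$-close to $\Sigma$ and carries infinitely many non-degenerate closed characteristics. So each of these open sets is dense, and their intersection is the required residual set.
\end{proof}

\end{document}
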